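\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\ddc}{dd^c}
\newcommand{\dc}{d^c}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathop{\mathrm{tr}}\nolimits}
\newcommand{\supp}{\mathop{\mathrm{supp}}\nolimits}
\newcommand{\C}{\mathbb{C}}

\title[Strict plurisubharmonicity]{Strict plurisubharmonicity for the complex Monge-Amp\`ere equation on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of Caffarelli's strict convexity theorem for the complex Monge-Amp\`ere equation on a compact K\"ahler manifold of any dimension. The density is only assumed to lie between two positive constants. In particular, the local potentials of the solution are harmonic on no analytic disc, and every point lies in sections of uniformly small diameter.
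\end{abstract}

\maketitle

\noindent{\bf Classification AMS 2020}: 32W20, 32U05, 32Q15, 35J96.

\tableofcontents

\section{Introduction}

In this paper, we look for the complex counterpart of strict convexity for solutions of the Monge-Amp\`ere equation. Consider a convex function whose Monge-Amp\`ere density lies between two positive constants. Caffarelli showed in \cite{Caf90} that its contact set with a supporting affine function is either a point or has no extreme point inside the domain. Hence the function is strictly convex if it has zero boundary values, or if it differs from a positive definite quadratic form by a periodic function. Moreover, its sections of height $t$ then shrink like a power of $t$ (see \cite{Caf91}). This is what allows one to localize the equation, and the real regularity theory is built on it.

For the complex equation, it has been an open problem to find such a theorem. With this motivation, Dinew-Dinew \cite{DD} studied minimum sets of plurisubharmonic (psh) functions with positive Monge-Amp\`ere density; see also Collins-Mooney \cite{CM}. Cheng-Xu \cite{CX} identified the existence of relatively compact sections as the first obstacle to a complex version of Caffarelli's theory. They constructed sections when the density is close to a constant and the solution is close to a smooth strictly psh function. On domains of $\C^n$, there are serious obstructions. B\l ocki \cite{Blo} gave a solution with smooth positive density which vanishes on a complex line, and Wang-Wang \cite{WW} gave a solution with density one and zero boundary values which is not even Dini continuous. On compact K\"ahler manifolds, we refer to \cite{LWZ} for recent $\mathcal C^{2,\alpha}$ estimates and to \cite{Cont} for second order estimates with continuous density. When the density is merely bounded above and below, to our knowledge it was not known whether the solution can degenerate along an analytic disc.

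We solve this problem on compact manifolds. Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$. We write $\ddc=i\partial\bar\partial$ and $\omega_\varphi=\omega+\ddc\varphi$. Fix $\Lambda\geq1$. We consider bounded $\omega$-psh solutions of
\begin{equation}\label{MA}
\omega_\varphi^n=e^f\omega^n,\qquad \|f\|_{L^\infty}\leq\Lambda .
\end{equation}
By \cite{Kol98,Kol03}, a solution exists as soon as $\int_Xe^f\omega^n=\int_X\omega^n$. It is continuous and unique up to a constant. One should not expect a pointwise bound $\omega_\varphi\geq c\,\omega$, since the corresponding bound already fails for the real equation (see \cite{Wang}). We measure strictness in the following way.

\begin{definition}[Modulus of strictness]\label{def strict}
Let $\theta$ be a positive function on $(0,1/e]$ with $\theta(t)\to0$ as $t\to0$. A continuous $\omega$-psh function $\varphi$ has modulus of strictness $\theta$ if for every $t\in(0,1/e]$, there is a smooth function $\psi$ on $X$ such that
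\[|\psi-\varphi|\leq t\qquad\text{and}\qquad \omega_\psi\geq\frac{t}{\theta(t)}\,\omega .\]
\end{definition}

Every continuous $\omega$-psh function satisfies these two inequalities with a constant $\theta$, as one sees by regularizing $(1-ct)\varphi$. The whole content of the definition is that $\theta$ tends to zero. For a convex function, the analogous property forbids line segments in the graph. For $A\geq1$, put
\[\Theta_A(t)=A\exp\Big(-\log(1/t)\,e^{-A\sqrt{\log\log(1/t)}}\Big).\]
For each $\varepsilon>0$, we have $\Theta_A(t)\leq\exp(-|\log t|^{1-\varepsilon})$ when $t$ is small. Here is our main result.

\begin{theorem}\label{thm main}
There is a constant $A$ depending only on $(X,\omega)$ and $\Lambda$ such that every solution of \eqref{MA} has modulus of strictness $\Theta_A$.
\end{theorem}

Neither of the two bounds on the density can be dropped (Example~\ref{example}). Our rate is slightly weaker than the power rate of the real theory; see Remark~\ref{remark rate}.

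In Section~\ref{sec metrics}, we will attach to $\varphi$ a K\"ahler metric $\eta_s$ for each scale $s\in(0,1]$, using the approximation scheme of Berman \cite{Ber}. These metrics have Ricci curvature bounded below. Theorem~\ref{thm main} amounts to the decay of $\tr_{\eta_s}\omega$ as $s\to0$, whereas the maximum principle only shows that this trace is bounded.

In Section~\ref{sec barrier}, we will construct quasi-psh barriers on geodesic balls of $\eta_s$. We have no control on the sectional curvature or on the collapsing of $\eta_s$, so the peak sections of Liu-Sz\'ekelyhidi \cite{LS} are not available. We only use that the gradient of a cut-off function is dominated by a closed positive form, which is the condition defining the complex Sobolev space of Dinh-Sibony \cite{DS}. We estimate mixed Monge-Amp\`ere integrals of such a function by an induction based on Stokes' formula and the Cauchy-Schwarz inequality. This is a variant of a technique of Vigny-Vu \cite{VV} and Do-Nguyen \cite{DN}. It gives barriers on balls of radius of order $\sqrt{\log\log(1/s)}$.

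In Section~\ref{sec strict}, we will prove Theorem~\ref{thm main}. The Harnack constant of these balls is much smaller than the number of dyadic scales between $s$ and $1$, and this leaves room for a pigeonhole argument over the scales.

In Section~\ref{sec appl}, we will deduce the geometric forms of the theorem. By a \textit{section} of $\varphi$, we mean a set $\{\varphi<\psi\}$ with $\psi$ smooth and $\omega$-psh. Unlike in \cite{CX}, we do not ask $\omega_\psi$ to vanish. Denote by $B(x,r)$ the geodesic balls of $\omega$.

\begin{theorem}\label{thm sections}
Let $\varphi$ be a solution of \eqref{MA}, let $x\in X$, and let $t\in(0,1/e]$ be such that $r:=\Theta_A(t)^{1/2}\leq1$. Then the following properties hold, with a constant $C\geq 1$ depending only on $(X,\omega)$.
\begin{itemize}
\item[(1)] There is a smooth $\omega$-psh function $\psi_x$ such that $\psi_x(x)\geq\varphi(x)+2t$ and
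\[B(x,r)\subset\{\varphi<\psi_x\}\Subset B(x,Cr).\]
\item[(2)] If $V$ is an analytic subset of $B(x,Cr)$ of pure dimension $k\geq1$ containing $x$, then $\int_V\omega_\varphi^k\geq t^k/C$.
\end{itemize}
In particular, the local potentials of $\omega_\varphi$ are not harmonic on any non-constant analytic disc.
\end{theorem}

A minimum set need not be a point in the complex setting, as the function $|\mathrm{Im}\,z|^2$ shows. The natural substitute is Catlin's property $(P)$. A compact set $E$ has this property if for every $M>0$, there is a smooth function $\lambda$ near $E$ with $0\leq\lambda\leq1$ and $\ddc\lambda\geq M\omega$. By Sibony \cite{Sib}, for $E\subset\C^n$, this means that the only Jensen measures of $E$ are the Dirac masses.

\begin{theorem}\label{thm minimum}
Let $\varphi$ be a solution of \eqref{MA}. Let $u$ be a potential of $\omega_\varphi$ on a chart $U$ and let $h$ be pluriharmonic on $U$. Then every compact subset of $\{u=h\}$ has property $(P)$.
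\end{theorem}

\section{Auxiliary K\"ahler metrics}\label{sec metrics}

From now until Subsection~\ref{subsec end}, we assume that $f$ is smooth. Then $\varphi$ is smooth and $\omega_\varphi>0$ by \cite{Yau}. A constant is called \textit{uniform} if it depends only on $(X,\omega)$ and $\Lambda$. The letters $c$ and $C$ denote positive uniform constants which may change from line to line.

We take $\dc=\frac i2(\bar\partial-\partial)$. For a K\"ahler form $\eta$, the operator $\tr_\eta\ddc$ is half of the Riemannian Laplacian, and $du\wedge\dc u\leq|\nabla u|^2_\eta\,\eta$ for every real function $u$.

\subsection{Construction and curvature}

Let $s\in(0,1]$. By the theorem of Aubin and Yau \cite{Aub,Yau}, there is a unique smooth function $\varphi_s$ such that
\[\omega_{\varphi_s}>0\qquad\text{and}\qquad\omega_{\varphi_s}^n=e^{(\varphi_s-\varphi)/s}\omega^n.\]
We put
\begin{equation}\label{def eta}
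b_s=\frac{\varphi_s-\varphi}{s},\qquad \eta_s=\frac{\omega_{\varphi_s}}{s}=\frac{\omega_\varphi}{s}+\ddc b_s,\qquad Y_s=\tr_{\eta_s}\omega .
\end{equation}
Note that $\omega\leq Y_s\eta_s$. We write $\Delta_s=\tr_{\eta_s}\ddc$, and we denote by $d_s$ and $B_s(x,R)$ the distance and the open balls of $\eta_s$.

\begin{lemma}\label{lemma metrics}
There is a uniform constant $K\geq1$ such that for every $s\in(0,1]$,
\begin{itemize}
\item[(1)] $|b_s|\leq\Lambda$;
\item[(2)] $Y_s\leq K$ and $\eta_s\leq Ks^{-n}\omega$;
\item[(3)] $\Ric(\eta_s)\geq-K\eta_s$ and $\Delta_sY_s\geq-KY_s$.
\end{itemize}
\end{lemma}

\begin{proof}
At a maximum point of $b_s$, we have $\omega_{\varphi_s}\leq\omega_\varphi$, and hence $e^{b_s}\leq e^f$. At a minimum point, the inequalities are reversed. This gives (1).

Since $\omega_{\varphi_s}^n=e^{b_s}\omega^n$ and $\omega_\varphi>0$, we have
\begin{equation}\label{ricci}
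\Ric(\eta_s)=\Ric(\omega)-\ddc b_s=\Ric(\omega)+\frac{\omega_\varphi}{s}-\eta_s\geq-\eta_s-C\omega .
\end{equation}
We use the Chern-Lu inequality in the form of \cite[Proposition 7.1]{JMR}: if $\Ric(\eta)\geq-a_1\eta-a_2\omega$ and the bisectional curvature of $\omega$ is at most $a_3$, with $a_i\geq0$, then
\[\tr_\eta\ddc\log\tr_\eta\omega\geq-a_1-(a_2+2a_3)\tr_\eta\omega .\]
So there is a uniform constant $C_0$ with
\begin{equation}\label{chernlu}
\Delta_s\log Y_s\geq-1-C_0Y_s .
\end{equation}
As $\Delta_s\varphi_s=ns-Y_s$, it follows that
\[\Delta_s\big(\log Y_s-(C_0+1)\varphi_s\big)\geq Y_s-1-(C_0+1)n .\]
Thus $Y_s\leq C$ at a maximum point of $\log Y_s-(C_0+1)\varphi_s$. The oscillation of $\varphi$ is uniformly bounded by \cite{Yau}, and so is that of $\varphi_s$ by (1). Therefore $Y_s\leq C$ on $X$.

The eigenvalues of $\eta_s$ with respect to $\omega$ are then at least $1/C$, and their product is $e^{b_s}s^{-n}$. This gives (2). Finally, (3) follows from (2), \eqref{ricci}, \eqref{chernlu} and the inequality $\Delta_sY_s\geq Y_s\Delta_s\log Y_s$.
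\end{proof}

\subsection{A linear estimate}

The next lemma says that a large value of $Y_s$ at one point is felt by the potential of $Y_s$ on a whole ball.

\begin{lemma}\label{lemma linear}
There is a uniform constant $C_1\geq1$ with the following property. Let $s\in(0,1]$, $R\geq1$ and $M,\delta>0$. Let $u\leq0$ be a continuous function on $X$ such that $\Delta_su\geq Y_s/M-\delta$ in the sense of distributions. Then
\[u(y)\leq\delta-e^{-C_1R}\,Y_s(y')/M\qquad\text{whenever } d_s(y,y')\leq2R .\]
\end{lemma}

\begin{proof}
Let $P_\tau=e^{\tau\Delta_s}$. Since $u\leq0$, we have for $\tau>0$
\[\partial_\tau\big(e^{-\tau}P_\tau u\big)=e^{-\tau}P_\tau(\Delta_su-u)\geq e^{-\tau}\big(P_\tau Y_s/M-\delta\big).\]
Integrating over $(0,\infty)$ gives
\begin{equation}\label{resolvent}
-u(y)\geq\frac1M\int_0^\infty e^{-\tau}P_\tau Y_s(y)\,d\tau-\delta .
\end{equation}
By Lemma~\ref{lemma metrics}(3), the function $e^{K\tau}P_\tau Y_s$ increases with $\tau$, so $P_1Y_s\geq e^{-K}Y_s$. Since $\Ric(\eta_s)\geq-K\eta_s$, the Harnack inequality of Li-Yau \cite{LY} gives, for $\tau>1$,
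\[P_1Y_s(y')\leq P_\tau Y_s(y)\,\tau^{C}\exp\Big(C\,\frac{d_s(y,y')^2}{\tau-1}+C(\tau-1)\Big),\]
where $C$ depends only on $n$ and $K$. Hence $P_\tau Y_s(y)\geq e^{-CR}Y_s(y')$ for $\tau\in[R+1,R+2]$. It remains to restrict the integral in \eqref{resolvent} to this interval.
\end{proof}

\section{Quasi-plurisubharmonic barriers}\label{sec barrier}

In this section, we first compare a function having small gradient with its psh envelope. We then apply the result to a cut-off function for the metric $\eta_s$.

\subsection{An exponential estimate for envelopes}

Let $\eta$ be any K\"ahler form on $X$; no curvature assumption is made in this subsection. Fix $x\in X$ and denote by $B_\rho$ the open $\eta$-ball of center $x$ and radius $\rho$. Let $w$ be a smooth function such that
\begin{equation}\label{cond w}
-1\leq w\leq0\qquad\text{and}\qquad\gamma:=\eta+\ddc w\geq\eta/2 .
\end{equation}

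\begin{lemma}\label{lemma CLN}
For $0\leq j\leq n$ and $\rho>0$, we have
$\int_{B_\rho}\eta^j\wedge\gamma^{n-j}\leq6^n\int_{B_{\rho+n}}\eta^n$.
\end{lemma}

\begin{proof}
Let $T$ be a product of $n-1$ factors, each equal to $\eta$ or $\gamma$. Let $0\leq\chi\leq1$ be a $1$-Lipschitz function equal to $1$ on $B_\rho$ and to $0$ outside $B_{\rho+1}$. By Stokes' formula and the Cauchy-Schwarz inequality,
\begin{align*}
\int_X\chi^2(2+w)\,\ddc w\wedge T&=-\int_X\chi^2\,dw\wedge\dc w\wedge T-2\int_X\chi(2+w)\,d\chi\wedge\dc w\wedge T\\
&\leq\int_X(2+w)^2\,d\chi\wedge\dc\chi\wedge T\leq4\int_{B_{\rho+1}}\eta\wedge T .
\end{align*}
As $1\leq2+w\leq2$, we get
\[\int_{B_\rho}\gamma\wedge T\leq\int_X\chi^2(2+w)\,\gamma\wedge T\leq6\int_{B_{\rho+1}}\eta\wedge T .\]
We apply this $n-j$ times.
\end{proof}

For a smooth function $F$, let $P_\eta(F)$ be the largest $\eta$-psh function which is at most $F$. It is of class $\mathcal C^{1,1}$ (see \cite{CZ,Tos}), and its Monge-Amp\`ere measure is carried by $\{P_\eta(F)=F\}$ (see \cite{BT}).

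\begin{proposition}\label{prop exp}
Let $a,R>0$. Let $F$ be a smooth function such that $dF\wedge\dc F\leq a^2\eta$ on $X$ and $F=\min_XF$ outside $B_R$. Then $p=P_\eta(F)$ satisfies
\[\int_{B_R}e^{(F-p-1)/a^2}\gamma^n\leq 12^n e\int_{B_{R+n+1}}\eta^n .\]
\end{proposition}

\begin{proof}
Put $\alpha=\eta+\ddc p$ and $W=6^n\int_{B_{R+n+1}}\eta^n$. Since $\min_XF\leq p\leq F$, we have $p=F=\min_XF$ outside $B_R$. So the measures $\alpha^j\wedge\gamma^{n-j}$ and $\eta^j\wedge\gamma^{n-j}$ agree outside $B_{R+1}$. They also have the same total mass. By Lemma~\ref{lemma CLN},
\begin{equation}\label{mixed mass}
\int_{B_R}\alpha^j\wedge\gamma^{n-j}\leq\int_{B_{R+1}}\eta^j\wedge\gamma^{n-j}\leq W\qquad\text{for }0\leq j\leq n .
\end{equation}

Choose a smooth function $\kappa$ on $\mathbb R$ with $\kappa=0$ on $(-\infty,0]$, $0\leq\kappa'\leq1$, and $\kappa'=1$ on $[1,\infty)$. The function $\Phi(\tau)=e^{\kappa(\tau/a^2)}-1$ vanishes for $\tau\leq0$ and satisfies
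\begin{equation}\label{Phi}
0\leq a^2\Phi'\leq\Phi+\mathbf 1_{(0,\infty)}\qquad\text{and}\qquad e^{\tau/a^2}\leq e\,(\Phi(\tau)+1).
\end{equation}
Define
\[v=F-p+w\qquad\text{and}\qquad I_j=\int_X\Phi(v)\,\alpha^j\wedge\gamma^{n-j}.\]
Since $w\leq0$, we have $\{v>0\}\subset\{p<F\}\subset B_R$. In particular, $I_n=0$.

Let $j<n$ and $T=\alpha^j\wedge\gamma^{n-j-1}$. This is a closed positive form with bounded coefficients, and $\Phi(v)\,\dc(v-F)$ has Lipschitz coefficients. So Stokes' formula applies. Using $\gamma-\alpha=\ddc(v-F)$ and the Cauchy-Schwarz inequality, we obtain
\begin{align*}
I_j-I_{j+1}&=\int_X\Phi'(v)\big(dv\wedge\dc F-dv\wedge\dc v\big)\wedge T\\
&\leq\frac14\int_X\Phi'(v)\,dF\wedge\dc F\wedge T\leq\frac{a^2}{2}\int_X\Phi'(v)\,\gamma\wedge T .
\end{align*}
In the last step, we used $dF\wedge\dc F\leq a^2\eta\leq2a^2\gamma$. By \eqref{Phi} and \eqref{mixed mass}, the right-hand side is at most $(I_j+W)/2$. Thus $I_j\leq2I_{j+1}+W$, and a descending induction gives $I_0\leq(2^n-1)W$. Finally, $v\geq F-p-1$, so
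\[\int_{B_R}e^{(F-p-1)/a^2}\gamma^n\leq e\,(I_0+W)\leq 2^n e\,W .\qedhere\]
\end{proof}

\subsection{Construction of the barriers}

For each $x\in X$, fix a chart $z$ which maps a neighborhood of $x$ onto the unit ball of $\C^n$, such that $z(x)=0$ and $c\,\ddc|z|^2\leq\omega\leq C\ddc|z|^2$. For $0<r<1/4$, let $\sigma_{x,r}$ be the probability measure proportional to
\[\mathbf 1_{\{|z|\leq r\}}\big(\ddc\log(|z|^2+r^2)\big)^n .\]
By scaling, the normalizing factor depends only on $n$. We will control the average of our barriers with respect to $\sigma_{x,r}$, rather than their value at $x$.

\begin{proposition}\label{prop barrier}
For each $\varepsilon\in(0,1/4]$, there is a constant $D\geq4$, depending only on $\varepsilon$, $(X,\omega)$ and $\Lambda$, with the following property. Let $x\in X$, $r\in(0,1/4)$ and $s\in(0,1]$ satisfy
\[L:=\log\log(1/r)\geq D^2\qquad\text{and}\qquad\supp\sigma_{x,r}\subset B_s(x,1).\]
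Put $R=D\sqrt L$. Then there is a continuous function $q\leq0$ on $X$ such that
\[\frac{\varepsilon}{s}\,\omega_\varphi+\ddc q\geq0,\qquad q\leq-1\ \text{ outside }B_s(x,R),\qquad\int q\,d\sigma_{x,r}\geq-\varepsilon .\]
\end{proposition}

\begin{proof}
Write $\eta=\eta_s$ and $\sigma=\sigma_{x,r}$. We will choose $D\geq4$ at the end; all the other constants are independent of $D$. Observe that $4\leq R\leq L$.

We first choose $w$. Let $0\leq\chi_0\leq1$ be a fixed smooth function supported in $\{|z|<1/2\}$ and equal to $1$ on $\{|z|\leq1/4\}$. Put $G=\chi_0\log(|z|^2+r^2)$, extended by zero. We have $-2e^L\leq G\leq0$. Moreover, $G$ is psh on $\{|z|<1/4\}$ and has uniformly bounded $\mathcal C^2$-norm elsewhere. Since $\omega\leq K\eta$, we get $\ddc G\geq-C_2\eta$ for a uniform constant $C_2\geq1$. Then $w=e^{-L}G/(2C_2)$ satisfies \eqref{cond w}. On $\{|z|\leq r\}$, we have $\gamma\geq\ddc w\geq0$. Hence
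\begin{equation}\label{gamma sigma}
\gamma^n\geq c\,e^{-nL}\sigma .
\end{equation}

Next, we choose $F$. By smoothing the distance function (see \cite{GW}), we find a smooth function $\varrho$ with $|\varrho-d_s(x,\cdot)|\leq1/2$ and $|\nabla\varrho|_\eta\leq2$. Let $\chi_1$ be a smooth function with $\chi_1=0$ on $(-\infty,3/8]$, $\chi_1=1$ on $[7/8,\infty)$ and $0\leq\chi_1'\leq3$. Put $F=-D\chi_1(\varrho/R)$. Then $-D\leq F\leq0$, $F=0$ on $B_s(x,1)$, and $F=-D$ outside $B_s(x,R)$. We also have $dF\wedge\dc F\leq a^2\eta$ with $a^2=36D^2/R^2=36/L$.

Let $p=P_\eta(F)$. By Lemma~\ref{lemma metrics}(3) and Bishop's volume comparison theorem, the $\eta$-volume of $B_s(x,R+n+1)$ is at most $e^{CR}$. Since $F=0$ on $\supp\sigma$, Proposition~\ref{prop exp} and \eqref{gamma sigma} give
\[\int e^{(-p-1)L/36}\,d\sigma\leq Ce^{nL+CR}\leq e^{C_3L}\]
for a uniform constant $C_3>0$. By Jensen's inequality, $\int p\,d\sigma\geq-1-36C_3$. We now take
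\[D=\frac{1+36C_3+2\Lambda}{\varepsilon}\qquad\text{and}\qquad q=\frac{p+b_s-\Lambda}{D}\cdot\]
As $-2\Lambda\leq b_s-\Lambda\leq0$, we have $q\leq F/D$ and $\int q\,d\sigma\geq-\varepsilon$. By \eqref{def eta},
\[D\,\ddc q\geq-\eta_s+\ddc b_s=-\omega_\varphi/s .\]
Since $1/D\leq\varepsilon$, the function $q$ has all the required properties.
\end{proof}

\section{Strict plurisubharmonicity}\label{sec strict}

In this section, we show that $\sup_XY_s$ is divided by two after a controlled number of scales, and we deduce Theorem~\ref{thm main}.

\subsection{Set up}

Put $\varepsilon=1/(12\Lambda e^{C_1})$, with $C_1$ as in Lemma~\ref{lemma linear}. Let $D$ be the constant given by Proposition~\ref{prop barrier} for this $\varepsilon$. Both constants are uniform. Fix a small number $s_*$, which is the scale we want to reach, and put
\[r=s_*^n,\qquad L=\log\log(1/r),\qquad R=D\sqrt L .\]
By Lemma~\ref{lemma metrics}(2), for $s\geq s_*$, every point of $\supp\sigma_{x,r}$ is at $d_s$-distance at most $Cs_*^{n/2}$ from $x$. So there is a uniform constant $\bar s\in(0,e^{-e})$ such that if $s_*\leq\bar s$, the hypotheses of Proposition~\ref{prop barrier} hold for all $x\in X$ and all $s\in[s_*,1]$. We assume that $s_*\leq\bar s$, and we define
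\[\delta=\frac\varepsilon2\,e^{-C_1R},\qquad N=\frac{n+2\Lambda}{\delta},\qquad m=\Big\lfloor\frac{4\Lambda}{\delta}\Big\rfloor+1 .\]

Let $M>0$. We say that a continuous function $h$ on $X$ is \textit{$M$-admissible at scale $s>0$} if
\[h\leq0\qquad\text{and}\qquad\frac{\omega_\varphi}{s}+\ddc h\geq\frac{\omega}{M}\cdot\]
Since $\omega_\varphi\geq0$, such a function is also $M$-admissible at every smaller scale.

\begin{lemma}\label{lemma admissible}
Let $s\in(0,1]$ and $\rho\geq1$. If $h$ is $M$-admissible at scale $Ns$, then
\[h(y)\leq\delta-e^{-C_1\rho}\,Y_s(y')/M\qquad\text{whenever }d_s(y,y')\leq2\rho .\]
\end{lemma}

\begin{proof}
The function $u=h-(b_s+\Lambda)/N$ is non-positive. By \eqref{def eta}, it satisfies $\ddc u\geq\omega/M-\eta_s/N$, and hence $\Delta_su\geq Y_s/M-n/N$. We apply Lemma~\ref{lemma linear} to $u$, and use that $h\leq u+2\Lambda/N$ and $(n+2\Lambda)/N=\delta$.
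\end{proof}

\subsection{Estimates}

The following proposition is the main step of the proof.

\begin{proposition}\label{prop halving}
If $t\leq1$ and $s_*\leq t'\leq N^{-m-1}t$, then $\sup_XY_{t'}\leq\frac12\sup_XY_t$.
\end{proposition}

\begin{proof}
Put $M=\sup_XY_t$. In this proof, admissible means $M$-admissible. Fix $x\in X$, and write $\sigma=\sigma_{x,r}$ and $s_k=N^{-k}t$. We claim that there is a function $h$ which is admissible at scale $s_m$ and satisfies
\begin{equation}\label{claim}
\int h\,d\sigma\geq-5\Lambda\varepsilon .
\end{equation}

We start with $h_0=b_t-\Lambda$. We have $-2\Lambda\leq h_0\leq0$ and $\omega_\varphi/t+\ddc h_0=\eta_t\geq\omega/M$. So $h_0$ is admissible at scale $s_0$. Let $1\leq k\leq m$, and suppose that we have constructed a function $h_{k-1}\geq-2\Lambda$ which is admissible at scale $s_{k-1}$. Put $s=s_k$ and $B=B_s(x,R)$. Let $q$ be the barrier given by Proposition~\ref{prop barrier} at scale $s$. There are two cases.

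\smallskip
\noindent\textit{Case 1: $Y_s(y')>\varepsilon M$ for some $y'\in B$.} Lemma~\ref{lemma admissible} with $\rho=R$ gives
\[h_{k-1}\leq\delta-\varepsilon e^{-C_1R}=-\delta\quad\text{on }B .\]
Define
\[h_k=h_{k-1}+\delta\max(1+q,0).\]
The added term lies in $[0,\delta]$ and vanishes outside $B$. Therefore $-2\Lambda\leq h_k\leq0$. Both $1+q$ and $0$ are $(\varepsilon\omega_\varphi/s)$-psh, and so is their maximum. Thus
\[\frac{\omega_\varphi}{s}+\ddc h_k\geq\frac\omega M+\Big(1-\frac1N-\delta\varepsilon\Big)\frac{\omega_\varphi}{s}\geq\frac\omega M\cdot\]
So $h_k$ is admissible at scale $s_k$, and we continue the construction. Moreover,
\begin{equation}\label{gain}
\int h_k\,d\sigma\geq\int h_{k-1}\,d\sigma+\delta(1-\varepsilon)\geq\int h_{k-1}\,d\sigma+\frac\delta2\cdot
\end{equation}

\smallskip
\noindent\textit{Case 2: $Y_s\leq\varepsilon M$ on $B$.} Then $\varepsilon\eta_s\geq\omega/M$ on $B$. Define
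\[h'=\varepsilon(b_s-\Lambda)+3\Lambda q\qquad\text{and}\qquad h=\max(h',h_{k-1}).\]
These functions are non-positive. Since $4\Lambda\varepsilon\leq1$, we have on $B$
\[\frac{\omega_\varphi}{s}+\ddc h'\geq\varepsilon\eta_s+(1-\varepsilon-3\Lambda\varepsilon)\frac{\omega_\varphi}{s}\geq\frac\omega M\cdot\]
Hence, on $B$, the function $h$ is the maximum of two $(\omega_\varphi/s-\omega/M)$-psh functions. Outside $B$, we have $h'\leq-3\Lambda<h_{k-1}$, so $h=h_{k-1}$ in a neighborhood of $X\setminus B$. It follows that $h$ is admissible at scale $s$, and hence at scale $s_m$. As $\int h'\,d\sigma\geq-2\Lambda\varepsilon-3\Lambda\varepsilon$, it satisfies \eqref{claim}, and we stop.

\smallskip
If Case 1 occurred for all $k=1,\ldots,m$, then \eqref{gain} would give $\int h_m\,d\sigma\geq-2\Lambda+m\delta/2>0$. This contradicts $h_m\leq0$. So Case 2 occurs at some step, and the claim is proved.

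By \eqref{claim}, there is a point $y\in\supp\sigma\subset B_{t'}(x,1)$ with $h(y)\geq-5\Lambda\varepsilon$. Since $Nt'\leq s_m$, we can apply Lemma~\ref{lemma admissible} with $s=t'$, $\rho=1$ and $y'=x$. We get
\[Y_{t'}(x)\leq e^{C_1}(\delta+5\Lambda\varepsilon)M\leq6\Lambda\varepsilon e^{C_1}M=M/2 .\]
As $x$ is arbitrary, the proposition follows.
\end{proof}

\begin{proposition}\label{prop decay}
There is a uniform constant $A_0$ such that $Y_s\leq\Theta_{A_0}(s)$ on $X$ for every $s\in(0,1/e]$.
\end{proposition}

\begin{proof}
We have $\Theta_{A_0}(s)\geq A_0s$. So for $s\geq\bar s$, the estimate follows from Lemma~\ref{lemma metrics}(2) if $A_0\geq K/\bar s$. Consider now $s=s_*\leq\bar s$. Put $\ell=\log(1/s_*)$ and $\mu=(m+1)\log N$. Then $\log\ell\geq1$ and $L=\log n+\log\ell$. By the definitions of $\delta$, $N$ and $m$,
\[\mu\leq e^{C\sqrt L}\leq e^{C_4\sqrt{\log\ell}}\]
for a uniform constant $C_4$. Let $J=\lfloor\ell/\mu\rfloor$. We apply Proposition~\ref{prop halving} with $t=s_*e^{j\mu}$ and $t'=s_*e^{(j-1)\mu}$ for $j=J,\ldots,1$. Together with Lemma~\ref{lemma metrics}(2), this gives
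\[Y_{s_*}\leq2^{-J}K\leq2K\exp\Big(-(\log2)\,\ell\,e^{-C_4\sqrt{\log\ell}}\Big).\]
The right-hand side is at most $\Theta_{A_0}(s_*)$ if $A_0\geq\max(2K,C_4+1)$.
\end{proof}

\subsection{Measurable densities}\label{subsec end}

We now remove the smoothness assumption on $f$.

\begin{proof}[End of proof of Theorem~\ref{thm main}]
Choose smooth functions $f^j$ converging to $f$ almost everywhere, with $|f^j|\leq2\Lambda$ and $\int_Xe^{f^j}\omega^n=\int_X\omega^n$. Let $\varphi^j$ be the smooth solution of $\omega_{\varphi^j}^n=e^{f^j}\omega^n$ with $\sup_X\varphi^j=\sup_X\varphi$. The densities are uniformly bounded and converge in $L^1$. So $\varphi^j\to\varphi$ uniformly, by Ko\l odziej's stability theorem \cite{Kol03}.

Let $t\in(0,1/e]$ and $s=t/(4\Lambda)$. Fix $j$ with $|\varphi^j-\varphi|\leq t/2$ and put $\psi=(\varphi^j)_s$. We apply Lemma~\ref{lemma metrics}(1) and Proposition~\ref{prop decay} to $\varphi^j$, with $2\Lambda$ in place of $\Lambda$. We obtain
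\[|\psi-\varphi|\leq2\Lambda s+\frac t2=t\qquad\text{and}\qquad\omega_\psi\geq\frac{s}{\Theta_{A_0}(s)}\,\omega .\]
It remains to see that $4\Lambda\,\Theta_{A_0}(s)\leq\Theta_A(t)$ for a uniform constant $A$. For small $t$, this holds because $\log(1/s)\geq\log(1/t)$ and $\log\log(1/s)\leq4\log\log(1/t)$. For the other values of $t$, it holds because $\Theta_{A_0}\leq A_0$ and $\Theta_A(t)\geq At$.
\end{proof}

\section{Sections and minimum sets}\label{sec appl}

In this section, $\varphi$ is any solution of \eqref{MA}. For a given $t$, we write $\theta=\Theta_A(t)$, and we let $\psi$ be the function given by Theorem~\ref{thm main} and Definition~\ref{def strict}.

\subsection{Geometric consequences}

\begin{proof}[Proof of Theorem~\ref{thm sections}]
Using the chart at $x$ and a cut-off function, we find a smooth function $\rho_x$ on $X$ such that
\[c_0\,d(x,\cdot)^2\leq\rho_x\leq d(x,\cdot)^2\qquad\text{and}\qquad\ddc\rho_x\leq\omega/2 .\]
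Here $d$ is the distance of $\omega$, and $c_0>0$ depends only on $(X,\omega)$. Put $\psi_x=\psi+3t-t\rho_x/\theta$ and $S=\{\varphi<\psi_x\}$. Then
\[\omega_{\psi_x}\geq\frac{t}{2\theta}\,\omega\qquad\text{and}\qquad2t-\frac t\theta\rho_x\leq\psi_x-\varphi\leq4t-\frac t\theta\rho_x .\]
Since $\theta=r^2$, we get $B(x,r)\subset S\subset B(x,2r/\sqrt{c_0})$. This proves (1).

Let $V$ be as in (2) and let $\tau>0$. The function $\max(\varphi,\psi_x-\tau)$ is $\omega$-psh and is equal to $\varphi$ outside a compact subset of $S$. By Stokes' formula, these two functions have the same Monge-Amp\`ere mass on $V\cap S$. Hence
\[\int_{V\cap S}\omega_\varphi^k\geq\int_{V\cap\{\varphi<\psi_x-\tau\}}\omega_{\psi_x}^k .\]
Letting $\tau\to0$, we obtain
\[\int_V\omega_\varphi^k\geq\Big(\frac{t}{2r^2}\Big)^k\int_{V\cap B(x,r)}\omega^k .\]
By Lelong's inequality, the last integral is at least $r^{2k}$ times a positive constant depending only on $(X,\omega)$. This gives (2), after enlarging $C$. For the last assertion, we apply (2) with $k=1$ and $t$ small, at a point where the disc is immersed.
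\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm minimum}]
The function $u-\varphi$ is a local potential of $\omega$, so it is smooth. Hence
\[\lambda=\frac12+\frac{u-h+\psi-\varphi}{4t}\]
is smooth on $U$. It takes values in $[1/4,3/4]$ on $\{u=h\}$, and therefore in $[0,1]$ near this set. Moreover, $\ddc\lambda=\omega_\psi/(4t)\geq\omega/(4\theta)$. Since $\theta\to0$ as $t\to0$, the theorem follows.
\end{proof}

\subsection{Examples and remarks}

\begin{example}\label{example}
Both bounds on the density are needed. Let $X=\mathbb P^n$ with $n\geq2$, and $\omega=\ddc g$ on $\C^n$, where $g=\log(1+|z|^2)-1$. For a psh function $u$ on $\C^n$ equal to $g$ outside a compact set, $\varphi=u-g$ extends to an $\omega$-psh function on $X$.

First, let $u$ be a regularized maximum of $0$ and $g$. Then $\varphi$ is smooth, so its density is bounded above, but $\omega_\varphi=0$ near the origin.

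Next, write $z=(z_1,z')$ and consider B\l ocki's function $u_0=(1+|z_1|^2)|z'|^{2-2/n}$. It is psh, and its Monge-Amp\`ere density is a positive multiple of $(1+|z_1|^2)^{n-2}$ (see \cite{Blo}). For $\tau>0$ small, we have $\tau u_0<g$ on $\{|z|=2\}$. Put $u=\max(\tau u_0,g)$ on $\{|z|\leq2\}$ and $u=g$ elsewhere. A maximum of two subsolutions is a subsolution, so $\omega_\varphi^n$ is bounded below by a positive multiple of $\omega^n$. However, $u$ vanishes on the disc $\{z'=0,\ |z_1|<1\}$.

In both cases, the proof of Theorem~\ref{thm sections} shows that $\varphi$ has no modulus of strictness.
\end{example}

\begin{remark}\label{remark rate}
In view of the real case, one may expect Theorem~\ref{thm main} to hold with a modulus $Ct^\alpha$ for some $\alpha>0$. We have not proved this. The only loss in our argument comes from the factor $e^{-nL}$ in \eqref{gamma sigma}, which reflects the capacity of a small coordinate ball. If Proposition~\ref{prop barrier} held with $R$ independent of $r$, then $N$ and $m$ would be uniform, and Section~\ref{sec strict} would give the power rate.
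\end{remark}

\end{document}
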